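# The Vlasov–Boltzmann equation for a self-interacting Lorentz gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the nonlinear Vlasov–Boltzmann equation of electron transport from Newton's laws. The microscopic system consists of $N$ particles that interact through a smooth mean-field force and move among fixed random obstacles with an inverse power potential. The limit holds on every finite time interval. The mean field depends on all the obstacles, but an entropy estimate shows that it carries too little information about them to bias the collisions. Recollisions, which can destroy the kinetic limit in a force field, are excluded by the regularizing effect of forward-peaked scattering. As a consequence, weak solutions of the Boltzmann–Poisson system are obtained by slowly removing a cutoff in the Coulomb interaction.

## 1. Introduction

### 1.1. The self-consistent Lorentz gas and the Boltzmann–Grad regime

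Charged particles crossing a medium of fixed impurities are commonly described by

$$
\partial_t f+v\cdot\nabla_xf+E\cdot\nabla_vf=Lf,\qquad E=-\nabla W*\rho,\qquad \rho=\int f\,dv,\qquad f|_{t=0}=f_0 . \tag{1.1}
$$

When $W$ is the Coulomb potential, this is the Boltzmann–Poisson system of semiconductor theory [MRS]. We take $x\in\mathbb T=\mathbb R^3/\mathbb Z^3$ and $v\in\mathbb R^3$.

The impurities have potential $|y|^{-p}$ with $p\ge4$, and force $k(y)=p\,y|y|^{-p-2}$. Let $v'(v,b)$ be the outgoing velocity for incoming velocity $v$ and impact vector $b\perp v$. With $\hat v=v/|v|$ and $\gamma=1-4/p\in[0,1)$,

$$
L\psi(v)=|v|\int_{v^\perp}\big(\psi(v')-\psi(v)\big)\,db=|v|^\gamma\int_{\mathbb S^2}\big(\psi(|v|\theta')-\psi(v)\big)B(\hat v\cdot\theta')\,d\theta' . \tag{1.2}
$$

The kernel $B$ is not integrable in the forward direction.

The microscopic model is the following. The obstacles form a Poisson process $\omega$ on $\mathbb T$ of intensity $\mu=\varepsilon^{-2}$. We identify $\omega$ with its periodic lift, and write $\#\omega$ for the number of points per cell. Independently of $\omega$, draw $z_1,\dots,z_N$ i.i.d. with density $f_0$. Particles that start at distance less than $d_\varepsilon=\varepsilon^{1-2/(p+6)}$ from an obstacle are discarded; they are a vanishing fraction. The others solve

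$$
\dot X_i=V_i,\qquad \dot V_i=F_\omega(X_i)+E_N(t,X_i), \tag{1.3}
$$

$$
F_\omega(x)=\sum_{c\in\omega}\frac1\varepsilon k\Big(\frac{x-c}{\varepsilon}\Big),\qquad E_N(t,x)=-\frac1N\sum_j\nabla W_\varepsilon(x-X_j(t)).
$$

The two halves of (1.1) have long been derived separately. Without obstacles, the Vlasov equation is obtained in [BH, Do]; see [LP] for the Coulomb force with a cutoff. Without interaction, the linear Boltzmann equation is obtained in [Ga, Sp, BBS] for obstacles of finite range. Truncated power laws are treated in [DP], rapidly decaying tails in [Ay, ET], and untruncated power laws formally in [NSV]. The recent derivations of the nonlinear Boltzmann equation [DHM, DJW] concern short-range interactions. We know of no derivation of (1.1) with a self-consistent field, and this coupling is the subject of the present work.

There are two obstructions. First, the Lorentz gas arguments require the field to be independent of the obstacles. In (1.3), moving one obstacle changes $E_N$, and later collisions amplify this change along every trajectory.

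Second, even a prescribed field can invalidate the Boltzmann equation. Desvillettes and Ricci [DR] exhibited smooth fields for which the Boltzmann–Grad limit is not Markovian, because the field brings particles back to places they have already visited. Such behavior cannot be assumed away when the field is itself an unknown.

The work of Alonso and Sun [AS] suggests that forward-peaked scattering should remove the second obstruction. They showed that a forward-peaked scattering operator is a fractional Laplacian in stereographic coordinates. It therefore regularizes in angle at once, and transport passes this regularity on to the position. We use the infinite mass and absolute continuity of the jump measure to prove that the limiting particle never meets its own past, *whatever the Lipschitz field*. The first obstruction is removed by counting information.

### 1.2. Notion of solution, main theorem and outline of the proof

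A *solution in a given Lipschitz field* $E(t,x)$ is a weakly continuous family of probability measures, with bounded speeds on $[0,T]$, that satisfies the first equation of (1.1) against $C^1$ test functions. It is a *solution of* (1.1) if it starts from $f_0$ and $E=-\nabla W*\rho$. For the Coulomb potential, a *weak solution* is a bounded nonnegative $f$ of finite energy that satisfies (1.1) against test functions compactly supported in $v$.

We assume the following on the interaction.

**(H)** The $W_\varepsilon$ are even, bounded in $C^2(\mathbb T)$, and converge in $C^1$ to $W$. There are $\alpha>0$ and $\beta>4/(p+6)$ with $3\alpha+2\beta<1$ such that

$$
|\widehat W_\varepsilon(m)|\le C\exp(-\varepsilon^{\alpha-\beta}|m|)\qquad\text{for }|m|>\varepsilon^{-\alpha}.
$$

This holds in each of the following cases:

- $p\ge4$ and $W_\varepsilon=W$ is an even trigonometric polynomial;
- $p>14$ and $W_\varepsilon=W$ is any even real-analytic function;
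- $p\geq 4$ and $W_\varepsilon$ is a Fejér mean, with frequencies $|m|\le\varepsilon^{-1/16}$, of any even $W\in C^{1,1}$.

Write $\nu_\varepsilon(t)=N^{-1}\sum_i\delta_{(X_i,V_i)(t)}$, and let $d_{BL}$ be the bounded Lipschitz distance.

**Theorem 1.1.** *Let $p\ge4$, $T>0$ and $N=N(\varepsilon)\ge\varepsilon^{-2}$. Let $f_0$ be a bounded probability density with bounded support.*

*(1) (Well-posedness) For every even $W\in C^{1,1}(\mathbb T)$, equation (1.1) has exactly one solution $f$ on $[0,T]$, and $f\le\|f_0\|_\infty$.*

*(2) (Kinetic limit) Under (H), for every $t\in[0,T]$,*

$$
d_{BL}(\nu_\varepsilon(t),f(t))+\|E_N-E\|_{L^\infty([0,T]\times\mathbb T)}\longrightarrow0\qquad\text{in probability as }\varepsilon\to0 .
$$

*(3) (Coulomb interaction) Let $W_\varepsilon$ be the Fourier series of the periodic Coulomb potential truncated at frequency $K(\varepsilon)$, where $K(\varepsilon)\to\infty$ slowly enough. Every sequence $\varepsilon\to0$ has a subsequence along which $\int_0^Td_{BL}(\nu_\varepsilon(t),f(t))\,dt\to0$ in probability, where $f$ is a weak solution of the Boltzmann–Poisson system.*

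No rate of convergence is obtained, and the Coulomb interaction without any cutoff is not covered.

Items (1) and (2) are proved in Section 5, and item (3) in Section 6. Section 2 studies the limiting process and proves that it does not return to its past.

Section 3 shows that the mean field and the far field of the obstacles are described, with exponential accuracy, by data of entropy $o(\mu)$. This rests on multipole expansions [GR] and on the metric entropy of analytic functions [KT]. The accuracy is sufficient to overcome the instability of the dynamics.

In Section 4 we condition on these data and use the entropy inequality, as in hydrodynamic limits [GPV]. It shows that the obstacles just ahead of a particle are still Poisson on average. A perturbed test function turns this into the collision operator. Section 5 identifies the limit up to the first self-intersection, a device borrowed from [KP], and closes the nonlinear equation.

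## 2. The Scattering Operator and the Limiting Process

This section collects the properties of (1.1) needed later.

### 2.1. Stereographic representation

Put $s=1/p$. By Lemma A.1,

$$
B=c\,|\theta-\theta'|^{-2-2s}+B_1,\qquad B_1\in L^1(\mathbb S^2). \tag{2.1}
$$

Thus, on each sphere $|v|=\text{const}$, $L$ is an operator of the class studied in [AS]. Let $\mathcal J:\mathbb R^2\to\mathbb S^2$ be the inverse stereographic projection. By [AS, Section 2], the quantity

$$
\|u\|_{H^s(\mathbb S^2)}^2:=\big\|(-\Delta)^{s/2}\big(\langle\cdot\rangle^{2s-2}\,u\circ\mathcal J\big)\big\|_{L^2(\mathbb R^2)}^2
$$

is comparable to $\iint|u(\theta)-u(\theta')|^2|\theta-\theta'|^{-2-2s}\,d\theta\,d\theta'+\|u\|_2^2$. Hence

$$
\|u\|^2_{H^s(\mathbb S^2)}\le C\iint|u(\theta)-u(\theta')|^2B\,d\theta\, d\theta'+C\|u\|^2_{2}. \tag{2.2}
$$

The jump measure $B\,d\theta'$ is absolutely continuous and has infinite mass. Since $2s<1$, we also have $\int|\theta-\theta'|B\,d\theta'<\infty$. Consequently $L$ maps Lipschitz functions to continuous ones, and $|L\psi|\le C|v|^{1+\gamma}\operatorname{Lip}\psi$.

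### 2.2. Stability

The next estimate combines the arguments of Dobrushin [Do] and Tanaka [Ta].

**Proposition 2.1.** *Let $\nu^1,\nu^2$ be solutions in Lipschitz fields $E^1,E^2$. Their Wasserstein distance $\mathfrak w(t)$ for the metric $|x-x'|+|v-v'|$ satisfies $\mathfrak w'\le C\mathfrak w+\|E^1(t)-E^2(t)\|_\infty$ almost everywhere.*

*Proof.* Let $\mathcal T^i$ be the flow of $\dot x=v$, $\dot v=E^i$. After smoothing $\varphi$ and $E^i$, the weak formulation gives, for Lipschitz $\varphi$,

$$
\langle\nu^i_t,\varphi\rangle=\langle\nu^i_{t'},\varphi\circ\mathcal T^i_{t',t}\rangle+\int_{t'}^t\langle\nu^i_r,L(\varphi\circ\mathcal T^i_{r,t})\rangle\,dr .
$$

In particular $\mathfrak w$ is Lipschitz. Take a Kantorovich potential $\varphi$ and an optimal plan $\pi$ at time $t$, and let $t'\uparrow t$. This yields

$$
\mathfrak w'\le C\mathfrak w+\|E^1-E^2\|_\infty+\int\big(L\varphi(z_1)-L\varphi(z_2)\big)\,d\pi .
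$$

On the support of $\pi$ we have $\varphi(z_1)-\varphi(z_2)=|z_1-z_2|$. Write $v_i=r_i\theta_i$, and let $O$ be a rotation of smallest angle with $O\theta_1=\theta_2$. Pair the jump $v_1\to r_1\theta'$ with the jump $v_2\to r_2O\theta'$, at the smaller of the two rates. Since $|r_1\theta'-r_2O\theta'|\le|v_1-v_2|$, the paired jumps contribute at most zero. The remaining jumps contribute at most $C|r_1^\gamma-r_2^\gamma|\max(r_1,r_2)\le C|r_1-r_2|$. ∎

Since $\|\nabla W*(\rho^1-\rho^2)\|_\infty\le C\mathfrak w$, Gronwall's lemma gives uniqueness for (1.1).

Proposition 2.1 also gives uniqueness of the one-time laws in the martingale problem for $v\cdot\nabla_x+E\cdot\nabla_v+L$. It therefore gives uniqueness for that problem [EK, Theorem 4.4.2]. Existence follows by truncating $B$ and passing to the limit, since the expected variation of the velocity stays bounded. We call the solution $Z=(X,V)$ the *Boltzmann process in the field $E$*.

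### 2.3. From angular to spatial spreading

A time $t>0$ is called *fresh* if $X(t)\notin X([0,t))$.

**Proposition 2.2.** *For the Boltzmann process in a Lipschitz field, almost surely every $t>0$ such that $V\ne0$ on $[0,t]$ is fresh. Almost surely no jump sends a velocity $v\neq0$ to $-v$.*

*Proof.* The second claim holds because the jump measure is absolutely continuous.

For the first, fix $t_0$, $x$, $r_0>0$ and $e\in\mathbb S^2$. We construct simultaneously the processes starting from $(x,r_0\theta)$ at time $t_0$, for all $\theta$ with $\theta\cdot e>0$. Let $n(\sigma)$ be the jump process on $\mathbb S^2$ with kernel $B$ and $n(0)=e$. Let $O_\theta$ be the smallest rotation taking $e$ to $\theta$. For $(t,X,r,P)\in\mathbb R\times\mathbb R^3\times(0,\infty)\times SO(3)$, solve

$$
\frac{dt}{d\sigma}=r^{-\gamma},\quad \frac{dX}{d\sigma}=r^{1-\gamma}Pn,\quad \frac{dr}{d\sigma}=r^{-\gamma}E\cdot Pn,\quad \frac{dP}{d\sigma}=r^{-1-\gamma}[Pn\times E]_\times P
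$$

with initial value $(t_0,x,r_0,O_\theta)$. Here $[u]_\times$ is the matrix of $u\times\cdot$. The velocity $V=rPn$ has drift $E$ in the time $t$, and by isotropy it jumps according to (1.2). So this is the Boltzmann process as long as $r>0$.

Let $\sigma_*$ be the smaller of a constant $\sigma_0(r_0)$ and the first time at which $|n-e|>\kappa_0$. For fixed $n$, the equations are Lipschitz in the unknowns near $r=r_0$. Hence, for $\sigma\le\sigma_*$,

$$
X(\sigma,\theta)=x+r_0^{1-\gamma}\big(\sigma\theta+\mathcal R(\sigma,\theta)\big),\qquad |\partial_\sigma\mathcal R|+\sigma^{-1}|\nabla_\theta\mathcal R|\le C\kappa_0+C(r_0)\sigma\le\tfrac12 ,
$$

once $\kappa_0$ and $\sigma_0$ are small. Thus $\sigma\theta\mapsto X$ is bi-Lipschitz on a half ball.

Let $\Gamma\subset\mathbb T$ be a curve of finite length. The preimage of its lift has finite length, so the radial projection of the preimage on $\mathbb S^2$ has area zero. For almost every $\theta$, therefore, the path avoids $\Gamma$ when $0<\sigma\le\sigma_*$.

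Say that $t$ is *in the window of $t_0$* if $0<t-t_0\le\delta_0(|V(t_0)|)$ and $|\hat V-\hat V(t_0)|\le\kappa_0/2$ on $[t_0,t)$. For a small enough continuous function $\delta_0>0$, such times correspond to $\sigma\le\sigma_*$.

Take $\Gamma=X([0,t_1])$ with $t_1$ rational. We use the compensation formula for the jumps, the Markov property and the absolute continuity of $B\,d\theta'$. They show that almost surely there is no jump time $t_0>t_1$ whose window contains a visit to $\Gamma$.

Now suppose $X(t)=X(t')$ with $t'<t$, and choose a rational $t_1\in(t',t)$. Jump times are dense because $B$ has infinite mass, and $V$ has a left limit at $t$. Hence $t$ lies in the window of some jump time $t_0>t_1$. This is the event just excluded. ∎

## 3. Technical Lemmas: Instability and Compression of the Forces

Here we bound the sensitivity of trajectories, and describe the forces with few data at a matching accuracy. From now on (H) is assumed, $\varepsilon$ is small, and constants do not depend on $\varepsilon$. Fix $\beta'\in(4/(p+6),\beta)$ and put

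$$
\lambda=\log^2(1/\varepsilon),\qquad h=\varepsilon^{3/5},\qquad \Lambda_0=\mu d_\varepsilon^2=\varepsilon^{-4/(p+6)},\qquad\Lambda=\varepsilon^{-\beta'},
$$

$$
\delta(x)=\min\{\operatorname{dist}(x,\omega),2d_\varepsilon\},\qquad a(x)=\frac1{\delta(x)}-\frac1{2d_\varepsilon}.
$$

Note that $\beta'<1/2$ and $d_\varepsilon\ll\varepsilon^{2/3}\ll h$.

### 3.1. Trajectories in a given field

Divide $\mathbb T$ into cubes of side $1/\lceil\varepsilon^{-2/3}\rceil$. Let $\mathcal E$ be the event that $\#\omega\le2\mu$ and that each cube contains at most $\lambda$ obstacles. Then $\mathbb P(\mathcal E^c)=O(\varepsilon^n)$ for all $n$. On $\mathcal E$,

$$
\sum_{c\in\omega}|x-c|^{-q}\le C_q\lambda\,\delta(x)^{-q}\qquad(q>3). \tag{3.1}
$$

A *trajectory* is a solution of $\dot X=V$, $\dot V=F_\omega(X)+E(t,X)$. The field $E$ ranges over a fixed bounded subset of $W^{1,\infty}([0,T]\times\mathbb T)$. The flow preserves Lebesgue measure, and we use this repeatedly.

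**Lemma 3.1.** *For each $v_0$ there are $v_1,c_*>0$, depending on the field only through a bound on $\|E\|_\infty$, with the following property. If $\omega\in\mathcal E$, every trajectory through a point with $|v|\le v_0$ and $\delta(x)\ge d_\varepsilon$ stays, on $[0,T]$, in*

$$
\mathcal K=\{|v|\le v_1,\ \delta(x)\ge c_*\varepsilon\}.
$$

*Moreover,*

$$
\int_{\mathcal K}|F_\omega|\,dz\le C,\qquad\int_{\mathbb T}a\,dx\le C\Lambda_0,\qquad|\{\delta<2d_\varepsilon\}|\le C\mu d_\varepsilon^3\to0 . \tag{3.2}
$$

*Proof.* Let $\Phi=\sum_c\varepsilon^p|x-c|^{-p}$. By (3.1), $\Phi=o(1)$ where $\delta\ge d_\varepsilon$. Along a trajectory, $(|V|^2+2\Phi)^{1/2}$ changes at rate at most $|E|$. This gives the first claim. For (3.2), integrate the contribution of each obstacle and use $\#\omega\le2\mu$. ∎

**Lemma 3.2.** *Let $\omega\in\mathcal E$, and let $Z$ be a trajectory in $\mathcal K$. Let $Z'$ have the same value at $t_0$ and solve the same equation with an additional force $\mathfrak e(t)$. As long as $|X-X'|\le c_*\varepsilon/2$,*

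$$
|Z-Z'|(t)\le\int_{t_0}^t\exp\Big(C\lambda\int_{t'}^t\big(\Lambda+a(X(r))\big)\,dr\Big)|\mathfrak e(t')|\,dt' .
$$

*Proof.* Put $A=\varepsilon^{p/2}\min\{\delta(X),d_\varepsilon\}^{-(p+2)/2}$. Then $1\le\Lambda_0\le A\le\Lambda_0+Ca(X)$ and $|\dot A|/A\le Ca(X)$. By (3.1), $|\nabla F_\omega|+|\nabla E|\le C\lambda A^2$ on the segment from $X$ to $X'$. Therefore $D=A|X-X'|+|V-V'|$ satisfies $\dot D\le C\lambda(\Lambda+a(X))D+|\mathfrak e|$. ∎

### 3.2. Compression

In the next two lemmas, $\eta_0>0$ is a small fixed exponent.

**Lemma 3.3.** *Let $Q\subset\mathbb T$ be a fixed cube. There is a function $\mathsf M(\omega)$, taking at most $\exp(\varepsilon^{\eta_0}\mu)$ values, with the following property. Suppose that $\omega,\omega'\in\mathcal E$ agree outside $U\subset Q$ and that $\mathsf M(\omega)=\mathsf M(\omega')$. Then, for any fixed $c_0>0$,*

$$
|F_\omega(x)-F_{\omega'}(x)|\le\exp\big(-c\lambda^2(1+\Lambda r)\big)\qquad\text{whenever }r=\operatorname{dist}(x,U)\ge c_0h .
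$$

*Proof.* Consider the dyadic subcubes $q$ of $Q$ with side $\ell\ge h/\lambda$. Let $c_q$ be their centers and put $K_\ell=\lceil\lambda^2(1+\Lambda\ell)\rceil$. The data $\mathsf M$ are the moments

$$
\sum_{c\in\omega\cap q}\big((c-c_q)/\ell\big)^{\mathbf n},\qquad|\mathbf n|\le K_\ell,
$$

rounded to multiples of $e^{-K_\ell}$. When $\#\omega>2\mu$, we give $\mathsf M$ a single dummy value. The logarithm of the number of values is at most

$$
C\sum_\ell\ell^{-3}K_\ell^4\le C\lambda^{11}(h^{-3}+\Lambda^4)\le\varepsilon^{\eta_0}\mu .
$$

Given $x$, take the largest dyadic side $\ell\le r/100$. Then $\ell\ge cr$. Only cubes $q$ of this side that meet $U$ contribute to $F_\omega-F_{\omega'}$.

For such a cube, the periodized force exerted at $x$ by an obstacle $c$ is holomorphic in $c$ on the polydisc of radius $4\ell$ about $c_q$, and is bounded there by $C/\varepsilon$. Expand it to order $K_\ell$. The Taylor remainder and the rounding together contribute at most $\varepsilon^{-C}e^{-K_\ell}$. Summing over $q$ finishes the proof. ∎

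**Lemma 3.4.** *There is a deterministic set $\mathcal N$ of fields, bounded in $W^{1,\infty}$ uniformly in $\varepsilon$, with $\log|\mathcal N|\le\varepsilon^{\eta_0}\mu$. There is also a random $\tilde E\in\mathcal N$ such that, on $\mathcal E$,*

$$
\|E_N-\tilde E\|_{L^\infty([0,T]\times\mathbb T)}\le e^{-\lambda^2\Lambda}. \tag{3.3}
$$

*Proof.* The fields $E_N$ and $\nabla_xE_N$ are bounded by (H). On $\mathcal E$, Lemma 3.1 keeps all retained particles in $\mathcal K$, so $\partial_tE_N$ is bounded too.

Fix $t_0$. By (3.1) and (H), the forces in (1.3) are holomorphic and bounded by $C\lambda/\varepsilon$ when each position moves a complex distance at most $c\varepsilon$ from its value at $t_0$. Apply Cauchy's existence theorem in the maximum norm over the particles. All the $X_j$ extend holomorphically to $|t-t_0|\le t_\varepsilon:=\varepsilon/\lambda^2$, with $|X_j(t)-X_j(t_0)|\le c\varepsilon$. These bounds do not depend on $N$.

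For $|m|\le\varepsilon^{-\alpha}$, the function $N^{-1}\sum_je^{-2\pi im\cdot X_j(t)}$ is then bounded by $2$ on this disc. Record its first $J=\lceil2\varepsilon^{-\beta}\rceil$ Taylor coefficients in the variable $(t-t_0)/t_\varepsilon$, rounded to multiples of $2^{-J}$. Do this for all such $m$, and for all $t_0$ in a grid of mesh $t_\varepsilon/2$.

The logarithm of the number of possible records is at most $C\lambda^2\varepsilon^{-1-3\alpha-2\beta}$, which is $o(\varepsilon^{\eta_0}\mu)$. By (H), two fields with the same record differ by at most $\varepsilon^{-C}\exp(-\varepsilon^{-\beta})\le e^{-\lambda^2\Lambda}$.

Let $\mathcal N$ consist of $0$ and one actual field for each record that occurs on $\mathcal E$. Let $\tilde E$ be the representative of the record of $E_N$ on $\mathcal E$, and $0$ otherwise. ∎

## 4. A Priori Estimates: Statistics of the Collisions

In this section trajectories are taken in the field $\tilde E$. We use only that $\tilde E\in\mathcal N$, so its correlation with $\omega$ is arbitrary. The symbol $o(1)$ may denote a random quantity that tends to zero in probability.

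Fix a smooth nonincreasing $\zeta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\kappa=-\zeta'$.

### 4.1. The obstacles ahead of a particle

Let $G(x,v,b)$, with $b\perp v$, be Lipschitz and compactly supported in $\{|v|\ge v_-\}$, where $v_->0$. For $z=(x,v)$ and $c\in\mathbb R^3$, write $c-x=\xi\hat v-\varepsilon b$ with $b\perp v$. Set

$$
J(z,c)=\frac1h\kappa\Big(\frac\xi h\Big)G(x,v,b),\qquad\Pi_G(z)=\sum_{c\in\omega}J(z,c),\qquad\bar G(z)=\mu\int J(z,c)\,dc=\int_{v^\perp}G\,db .
$$

Thus $\Pi_G$ counts the obstacles on a collision course at distance about $h$. We have $\int|J(z,c)|\,dz\le C\varepsilon^2$ and $\operatorname{Lip}_zJ\le C\varepsilon^{-2}$.

We need two weights. Fix a small $\tau>0$ and let $t\ge\tau$. The first weight depends on the recent past of the trajectory with $Z(t)=z$:

$$
w_t(z)=\zeta\Big(\frac{2d_\varepsilon}{\delta(X(t))}\Big)\,\zeta\Big(\frac8{v_-}\sup_{0\le r\le\tau}|V(t-r)-V(t)|\Big)\,\zeta\Big(\int_0^\tau\frac{a(X(t-r))}{1+\Lambda r}\,dr\Big).
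$$

The second depends on the whole past. Take $t_1>\tau$, $\eta>0$, $g\in C_c^\infty(t_1,T)$, and a bounded Lipschitz functional $Y$ of $X|_{[0,t_1]}$. With $n_\tau(t)=\operatorname{dist}(X(t),X([0,t-\tau]))$, put

$$
\varpi(t)=g(t)\,Y\,\zeta\Big(\frac\eta{n_\tau(t)}\Big),\qquad
\varpi_\varepsilon(t)=\varpi(t)\,\zeta\Big(\frac{2d_\varepsilon}{\delta(X(0))}\Big)\frac1\tau\int_{t-\tau}^t\zeta\Big(\frac1\Lambda\int_0^{t'}a(X)\Big)dt' .
$$

**Proposition 4.1.** *For every $t\in[\tau,T]$, as $\varepsilon\to0$,*

$$
\mathbb E\Big|\int w_t\,(\Pi_G-\bar G)\,dz\Big|\to0,\qquad
\mathbb E\Big|\int f_0(z_0)\,\varpi_\varepsilon(t)\,\big[w_t(\Pi_G-\bar G)\big](Z(t))\,dz_0\Big|\to0 .
$$

*Proof.* By the invariance of Lebesgue measure, both integrals have the form

$$
\int m(z_0;\omega)\,(\Pi_G-\bar G)(Z^\omega(t))\,dz_0 ,
$$

with $m$ bounded. Here $z_0$ is the state at time $t_0=t-\tau$ in the first case, and at $t_0=0$ in the second.

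*Step 1: slabs.* By a partition of unity, we may assume two things about the support of $G$. First, $v\cdot e\ge|v|/2$ for one signed coordinate vector $e$. Second, $x$ lies in the middle half of a cube $Q$ of diameter at most $\min\{\eta/4,1/10\}$.

Cut $Q$ into slabs $S_1,\dots,S_n$ orthogonal to $e$, of equal thickness in $[h/12,h/6]$, ordered along $e$. Put $U_j=\bigcup_{i\ge j}S_i$ and

$$
\Delta_j(z;\omega)=\sum_{c\in\omega\cap S_j}J(z,c)-\mu\int_{S_j}J(z,c)\,dc .
$$

Then $\Pi_G-\bar G=\sum_j\Delta_j$.

Let $\mathsf D=(\mathsf M(\omega),\tilde E)$. Its Shannon entropy satisfies $H(\mathsf D)\le2\varepsilon^{\eta_0}\mu$. For a given $j$, let $\omega'$ be a conditionally independent copy of $\omega$ given $(\mathsf D,\omega\setminus U_j)$. Define

$$
\Xi_j=\int m(z_0;\omega')\,\Delta_j(Z^{\omega'}(t);\omega)\,dz_0 ,
$$

where the trajectories in $\omega'$ use the same field $\tilde E$.

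*Step 2: resampling barely changes the past.* Let $\omega,\omega'\in\mathcal E$. Suppose that $m(z_0;\omega)\ne0$ and that $J(Z^\omega(t),c)\ne0$ for some point $c\in S_j$. The first factor of $w_t$ and Lemma 3.1 keep $Z^\omega$ in $\mathcal K$.

Since $(c-X(t))\cdot e\ge h/3$, the point $X(t)$ lies at least $h/6$ behind $U_j$. The second factor of $w_t$ gives $V\cdot e\ge v_-/4$ on $[t-\tau,t]$. At earlier times, if there are any, the factor $\zeta(\eta/n_\tau)$ keeps the path at distance at least $\eta/4$ from $Q$. The factors containing $a$ control its integral. Altogether, for $0\le r\le t-t_0$,

$$
\operatorname{dist}(X(t-r),U_j)\ge c(r+h),\qquad\int_{t-r}^ta(X)\le C(1+\Lambda r). \tag{4.1}
$$

By Lemma 3.3, replacing $\omega$ by $\omega'$ changes the force at time $t-r$ by at most $\exp(-c\lambda^2(1+\Lambda r))$. By Lemma 3.2, this error is amplified by at most $\exp(C\lambda(1+\Lambda r))$. A continuity argument gives

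$$
\sup_{[t_0,t]}|Z^\omega-Z^{\omega'}|\le e^{-\lambda}.
$$

Both paths stay at distance much larger than $d_\varepsilon$ from $U_j$. Near them, the functions $\delta$ and $a$ are therefore the same in the two configurations. The weights and $\Delta_j$ have Lipschitz constants polynomial in $1/\varepsilon$. Hence the integrands $m(z_0;\omega)\Delta_j(Z^\omega(t);\omega)$ and $m(z_0;\omega')\Delta_j(Z^{\omega'}(t);\omega)$ differ by at most $\varepsilon^{-C}e^{-\lambda}$.

The same argument applies with the two trajectories exchanged. If neither satisfies the assumption, both integrands vanish. The relevant $z_0$ lie in a bounded set.

Finally, both integrals are always bounded by $C(1+\#\omega/\mu)$, so the event where $\omega$ or $\omega'$ is not in $\mathcal E$ is negligible. Therefore

$$
\mathbb E\Big|\int m(z_0;\omega)\Delta_j(Z^\omega(t);\omega)\,dz_0-\Xi_j\Big|\le\varepsilon^{10}. \tag{4.2}
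$$

*Step 3: entropy.* We can write $\Xi_j=\sum_{c\in\omega\cap S_j}u(c)-\mu\int_{S_j}u$, where

$$
u(c)=\int m(z_0;\omega')J(Z^{\omega'}(t),c)\,dz_0 .
$$

The function $u$ is determined by $(\omega',\mathsf D)$. The invariance of Lebesgue measure gives $|u|\le C/\mu$. If $\omega\cap S_j$ were Poisson and independent of $u$, then for $0<\vartheta\le1$ we would have

$$
\log\mathbb Ee^{\vartheta\mu|\Xi_j|}\le\log2+C\vartheta^2\mu|S_j| .
$$

In fact, conditionally on $(\mathsf D,\omega\setminus U_j,\omega')$, the law of $\omega\cap S_j$ is its law given $(\mathsf D,\omega\setminus U_j)$. Since $\omega\cap S_j$ is independent of $\omega\setminus U_j$, the mean relative entropy of this law with respect to the Poisson law equals

$$
I_j=H(\mathsf D\mid\omega\setminus U_j)-H(\mathsf D\mid\omega\setminus U_{j+1}).
$$

The entropy inequality gives $\vartheta\mu\,\mathbb E|\Xi_j|\le I_j+\log2+C\vartheta^2\mu|S_j|$. The $I_j$ telescope, so

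$$
\sum_j\mathbb E|\Xi_j|\le\frac{H(\mathsf D)+C/h}{\vartheta\mu}+C\vartheta .
$$

Take $\vartheta=\varepsilon^{\eta_0/2}$ and combine with (4.2). ∎

The function $\Pi_G$ is concentrated on a small set, so the points with $w_t<1$ could in principle carry many collisions. The total count shows that they do not.

**Corollary 4.2.** *If $G$ does not depend on $x$, then*

$$
\int(1-w_t)\big(\Pi_{|G|}+\overline{|G|}\big)\,dz\le C_G\,\tau+o(1).
$$

*Proof.* We have $\int\Pi_{|G|}\,dz=(\#\omega/\mu)\int\overline{|G|}\,dz$, and $\#\omega/\mu\to1$. Subtracting the first statement of Proposition 4.1 gives

$$
\int(1-w_t)\Pi_{|G|}\,dz=\int(1-w_t)\overline{|G|}\,dz+o(1).
$$

By (3.2) and Markov's inequality, on $\mathcal E$ the points of bounded speed with $w_t<1$ have measure at most $C(\mu d_\varepsilon^3+\tau+\Lambda_0\Lambda^{-1}\log\Lambda)$. ∎

### 4.2. From the obstacles ahead to the collision operator

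**Lemma 4.3.** *Let $\psi\in C_c^\infty(\mathbb R^3\setminus\{0\})$ and $R\ge1$, and put*

$$
G(v,b)=|v|\big(\psi(v'(v,b))-\psi(v)\big)\,\zeta(|b||v|/R).
$$

*There is a function $\psi_\varepsilon(x,v)$ such that, along trajectories in $\mathcal K$,*

$$
\frac d{dt}\psi_\varepsilon(Z)=\big(\tilde E\cdot\nabla\psi+\Pi_G+\mathrm{Err}\big)(t,Z).
$$

*On $\mathcal E$ we have $\int_{\mathcal K}|\psi_\varepsilon-\psi|\,dz=o(1)$ and $\sup_t\int_{\mathcal K}|\mathrm{Err}|\,dz\le CR^{2-p}+o(1)$. Moreover $|\bar G-L\psi|\le CR^{2-p}$. The constant $C$ does not depend on $R$.*

*Proof.* Let $v_+(y,v)$ be the final velocity for the two-body motion $\ddot y=k(y)$, and let $\mathcal A=v\cdot\nabla_y+k\cdot\nabla_v$. The function $u=\psi(v_+)-\psi(v)$ satisfies $\mathcal Au=-k\cdot\nabla\psi$.

Choose $\chi_0\in C_c^\infty(0,\infty)$ equal to $1$ on all energies $|v|^2/2+|y|^{-p}$ with $v\in\operatorname{supp}\psi$ and $|y|\ge c_*$. Put

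$$
\chi=\chi_0\big(|v|^2/2+|y|^{-p}\big)\,\zeta(|y\times v|/R),\qquad\Psi=u\,\chi\,\zeta(\varepsilon|y|/h).
$$

Then $\mathcal A\chi=0$. By Lemma A.2, uniformly in $v$,

$$
\int|\Psi|\,dy\le C_R\,h/\varepsilon,\qquad\int|\nabla_v\Psi|\,dy\le C_R\,(h/\varepsilon)^2 .
$$

With $y_c=(x-c)/\varepsilon$, define $\psi_\varepsilon=\psi+\sum_c\Psi(y_c,v)$. Then $\int_{\mathcal K}|\psi_\varepsilon-\psi|\le C_Rh$. The derivative of $\psi_\varepsilon$ along a trajectory is

$$
\tilde E\cdot\nabla\psi+\frac1\varepsilon\sum_c\big(k\cdot\nabla\psi+\mathcal A\Psi\big)(y_c,v)+\sum_c\Big(\tilde E+\frac1\varepsilon\sum_{c'\ne c}k(y_{c'})\Big)\cdot\nabla_v\Psi(y_c,v).
$$

On $\mathcal K$ we have $|y_{c'}|\ge c_*$. By the Mecke formula, the integral over $\mathcal K$ of the absolute value of the last sum has expectation at most $C_Rh^2/\varepsilon=C_R\varepsilon^{1/5}$. Pairs of translates of one obstacle contribute less than this.

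For the middle sum,

$$
k\cdot\nabla\psi+\mathcal A\Psi=\big(1-\chi\,\zeta(\varepsilon|y|/h)\big)k\cdot\nabla\psi-\frac\varepsilon h\,\kappa(\varepsilon|y|/h)\,\frac{v\cdot y}{|y|}\,u\chi .
$$

On $\mathcal K$, the first term vanishes unless $|y|\ge cR$. Its integral in $y$ is therefore $O(R^{2-p})$.

The second term is supported in a tube of volume at most $C_Rh/\varepsilon$. Write $y=b-\xi'\hat v$ there. By Lemma A.2, this term equals

$$
\frac\varepsilon h\big[\kappa(\varepsilon\xi'/h)G(v,b)+o(1)\big]
$$

on the incoming half $\xi'>0$, and $(\varepsilon/h)\,o(1)$ on the outgoing half. The main part sums to $\Pi_G$.

On $\mathcal E$, every $\phi\geq0$ satisfies $\int_{\mathbb T}\varepsilon^{-1}\sum_c\phi(y_c)\,dx\le2\int\phi\,dy$. This bounds the remaining errors. The estimate on $\bar G$ follows from $|v'-v|\le C|b|^{-p}$. ∎

Let $\mathcal Z=\mathcal Z(\omega,\tilde E)$ be the set of $z_0\in\operatorname{supp}f_0$ with $\delta(x_0)=2d_\varepsilon$ and $\int_0^Ta(X)\le\Lambda$. By (3.2), $\int_{\mathcal Z}f_0\to1$ uniformly on $\mathcal E$.

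**Proposition 4.4.** *Let $\psi$ and $R$ be as in Lemma 4.3. On $\mathcal E$,*

$$
\Big|\int_{\mathcal Z}f_0\int_0^T\Big[\dot\varpi\,\psi(V)+\varpi\,\big(\tilde E\cdot\nabla\psi+L\psi\big)\Big]dt\,dz_0\Big|\le CR^{2-p}+C_R\,\tau+o(1). \tag{4.3}
$$

*The constants do not depend on $\eta$ or $\tau$.*

*Proof.* Where $\varpi_\varepsilon\not\equiv0$, the trajectory stays in $\mathcal K$ and $\dot\varpi_\varepsilon$ is bounded uniformly in $\varepsilon$. Multiply the identity of Lemma 4.3 by $f_0\varpi_\varepsilon$, integrate, and integrate by parts in time.

Now split

$$
\Pi_G-\bar G=w_t(\Pi_G-\bar G)+(1-w_t)(\Pi_G-\bar G).
$$

Proposition 4.1 handles the first part and Corollary 4.2 the second. Both may be integrated in $t$ by dominated convergence.

Lemma 4.3 allows us to replace $\psi_\varepsilon$ by $\psi$ and $\bar G$ by $L\psi$. Finally, $\varpi_\varepsilon=\varpi$ on $\mathcal Z$, and the complement of $\mathcal Z$ contributes $o(1)$. ∎

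## 5. Convergence to the Nonlinear Equation

We first identify the limit of the motion in the field $\tilde E$, and then return to the $N$ particles.

Fix countable dense families of the data $\psi,g,Y,t_1$, and let $R,1/\tau,1/\eta$ range over large integers. A sequence of realizations, with $\varepsilon_n\to0$, is *typical* if $\omega_n\in\mathcal E$ and all the corresponding remainders $o(1)$ in (4.3) tend to zero.

**Proposition 5.1.** *Consider a typical sequence along which $\tilde E_n\to E$ uniformly. For each $t\in[0,T]$, the law of $Z(t)$ under $f_01_{\mathcal Z}\,dz_0$ converges to that of the Boltzmann process in the field $E$ with initial law $f_0$.*

*Proof. Step 1: compactness.* The speeds are bounded. By (3.2), the expected variation of $V$ on $[t,t']$ is at most $C(t'-t)$. Along a subsequence, $(X,V)$ therefore converges in law in $C([0,T])\times L^1(0,T)$. The limit $V=\dot X$ has a right-continuous version that obeys the same bound.

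This bound also shows that $Z(t)$ converges in law at every fixed time, and that the initial law is $f_0$. The limit law of $Z(t)$ has density at most $\|f_0\|_\infty$.

The potential $\Phi(X(t))$ tends to zero in measure. In the limit, the energy identity becomes $\frac12|V(t)|^2=\frac12|V(0)|^2+\int_0^tV\cdot E$. Thus $|V|$ is Lipschitz. A path that reaches $V=0$ spends time at least $cr$ in $\{|v|\le r\}$, while the expected time spent there is $O(r^3)$. Hence almost surely $V$ never vanishes.

*Step 2: the equation at fresh times.* In a Skorokhod representation, the weights $\varpi$ converge uniformly and their derivatives converge weakly-$*$. So (4.3) passes to the limit:

$$
\Big|\mathbb E\int_0^T\varpi\,\big[d\psi(V)-(E\cdot\nabla\psi+L\psi)\,dt\big]\Big|\le CR^{2-p}+C_R\tau .
$$

Let $\eta\to0$, then $\tau\to0$, then $R\to\infty$. The factor $\zeta(\eta/n_\tau(t))$ tends to the indicator of the fresh times, and dominated convergence applies. Since $g$ and $Y$ are arbitrary,

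$$
\int_{(0,t]}1_{\mathrm{fresh}}\,\big[d\psi(V)-(E\cdot\nabla\psi+L\psi)\,dr\big] \tag{5.1}
$$

is a martingale for the right-continuous filtration of $X$. The indicator is predictable because it is a function of the stopped continuous path.

Because $V\ne0$, the restriction on the support of $\psi$ can be removed by approximation. The product rule then extends (5.1) to test functions of $(x,v)$, with the added term $v\cdot\nabla_x\psi$.

*Step 3: all times are fresh.* Let $I$ be the predictable interval of times $t$ such that all of $(0,t]$ is fresh, and let $T_*$ be its endpoint. We have $T_*>0$ because $V(0+)\ne0$.

Integrate $1_I$ against (5.1). The process with position $X$ and velocity $V(0)+\int1_I\,dV$ solves the martingale problem stopped at $T_*$. Continue it after $T_*$ by the Boltzmann process. By uniqueness, the result $\bar Z$ is the Boltzmann process in the field $E$, and $\bar X=X$ on $[0,T_*]$.

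Suppose that $T_*<T$. Proposition 2.2 shows that $T_*$ is fresh. Hence $T_*\in I$, and $V=\bar V$ on $[0,T_*]$. The same proposition gives $V(T_*)\ne-V(T_*-)$.

These two vectors have the same nonzero length. So some component of $X$ is strictly increasing on a neighborhood $[T_*-r,T_*+r]$. In addition, $X(T_*)$ is at positive distance from $X([0,T_*-r])$. All times slightly larger than $T_*$ are therefore fresh, which is a contradiction.

Thus $T_*=T$ almost surely, and every subsequential limit is the Boltzmann process. ∎

*Proof of Theorem 1.1, items (1) and (2).* Let $\tilde Z(t;z)$ denote the flow in $(\omega,\tilde E)$, and let $\varphi$ be bounded. Condition on $\omega$. Apply Hoeffding's inequality for each field in $\mathcal N$, and take a union bound. Since $\log|\mathcal N|=o(N)$,

$$
\frac1N\sum_{i=1}^N1_{\mathcal Z}(z_i)\,\varphi(\tilde Z(t;z_i))-\int_{\mathcal Z}\varphi(\tilde Z(t;z))f_0(z)\,dz\longrightarrow0 \tag{5.2}
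$$

in probability. This holds although $\tilde E$ depends on the $z_i$.

Every particle with $z_i\in\mathcal Z$ is retained. On $\mathcal E$, Lemma 3.2 and (3.3) give for such a particle

$$
\sup_{t\le T}|(X_i,V_i)(t)-\tilde Z(t;z_i)|\le T e^{C\lambda\Lambda-\lambda^2\Lambda}\longrightarrow0 . \tag{5.3}
$$

Fix $t$. Take any sequence $\varepsilon_n\to0$ and any events whose probabilities stay bounded below. By a diagonal argument, we can choose one realization in each event so that two conditions hold:

- the sequence is typical;
- (5.2) holds for a countable convergence-determining family of Lipschitz functions $\varphi$, including $\varphi=1$, at $t$ and at all rational times.

By the Arzelà–Ascoli theorem, $\tilde E_n\to E$ along a subsequence, and $E_N$ has the same limit. Proposition 5.1, (5.2) and (5.3) show that $\nu_{\varepsilon_n}$ converges at these times to the solution $f$ in the field $E$.

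Passing to the limit in the definition of $E_N$ gives $E=-\nabla W*\rho$ at rational times, and then at all times by continuity. Thus $f$ solves (1.1), and $f\le\|f_0\|_\infty$. By Proposition 2.1 it is the only solution.

If item (2) failed, we could apply this construction to the events on which the error exceeds a fixed positive number, and reach a contradiction. This proves item (2).

Every even $W\in C^{1,1}$ is the limit of a family satisfying (H). So the construction also proves existence in item (1). ∎

## 6. The Coulomb Limit

It remains to remove the cutoff in the interaction. Let $W^K$ have Fourier coefficients $(4\pi^2|m|^2)^{-1}$ for $0<|m|\le K$, and zero otherwise. Let $(f^K,E^K)$ be the corresponding solution of (1.1).

*Proof of Theorem 1.1, item (3).* Since $L|v|^2=0$, the energy $\int|v|^2f^K+\int|E^K|^2$ is conserved. It is bounded uniformly in $K$.

Together with $f^K\le\|f_0\|_\infty$, this bounds $\rho^K$ in $L^\infty_tL^{5/3}_x\subset L^\infty_tH^{-3/10}_x$. Hence $E^K$ is bounded in $L^\infty_tH^{7/10}_x$. The continuity equation bounds $\partial_tE^K$ in $L^\infty_tH^{-2}_x$.

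Along a subsequence, therefore, $E^K\to E$ in $C([0,T];L^2)$, and $f^K(t)\to f(t)$ weakly for every $t$. The limit is a weak solution, with $E$ the Coulomb field of $\rho-1$.

For each fixed $K$, item (2) gives $\int_0^Td_{BL}(\nu_\varepsilon,f^K)\,dt\to0$ in probability. By a diagonal argument, this remains true when $K=K(\varepsilon)$ grows slowly enough. The result follows. ∎

The argument of [AS] shows that the limit keeps its angular regularity, and that the direction-resolved densities converge strongly.

**Proposition 6.1.** *For $\chi\in C_c^\infty(0,\infty)$, the functions*

$$
u^K(t,x,\theta)=\int f^K(t,x,r\theta)\chi(r)\,dr
$$

*are bounded in $L^2_{t,x}H^s(\mathbb S^2)$ and relatively compact in $L^2((0,T)\times\mathbb T\times\mathbb S^2)$.*

*Proof.* By Proposition 2.1, $f^K$ is the weak limit of the solutions in the field $E^K$ with truncated kernels. Their $L^2$ identity, lower semicontinuity and (2.2) give the first bound.

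Locally in $v$, the function $(\partial_t+v\cdot\nabla_x)f^K=Lf^K-\nabla_v\cdot(E^Kf^K)$ is bounded in $L^2_{t,x}H^{-1}_v$, and $f^K$ is bounded in $L^2$. Under these hypotheses, the averaging lemma of [DL] bounds every smooth compactly supported velocity average in $H^{1/4}_{\mathrm{loc}}$ in $(t,x)$.

Each spherical harmonic coefficient of $u^K$ is therefore relatively compact in $L^2_{t,x}$. The $H^s$ bound makes the tail of the expansion uniformly small. ∎## Appendix A. Two-body scattering

### A.1. The cross section

**Lemma A.1.** *The kernel in (1.2) satisfies (2.1), with $s=1/p$.*

*Proof.* At unit speed, put $q=|b|^{-p}$. The deflection angle is

$$
\phi=\pi-2\int_0^{x_0}(1-x^2-2qx^p)^{-1/2}\,dx ,
$$

where $x_0$ is the zero of the expression in parentheses. The substitution $y^2=x^2+2qx^p$ gives

$$
\phi=2\int_0^1\Big(1-\frac{\sqrt{1+2m}}{1+pm}\Big)\frac{dy}{\sqrt{1-y^2}},\qquad m(1+2m)^{(p-2)/2}=qy^{p-2}.
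$$

The fraction $\sqrt{1+2m}/(1+pm)$ has negative derivative and decreases from $1$ to $0$. Hence $\phi$ is smooth in $q\ge0$, has positive derivative, and increases from $0$ to $\pi$.

From $B\sin\phi\,d\phi=p^{-1}q^{-1-2s}\,dq$ we obtain $B=c\,\phi^{-2-2s}(1+O(\phi))$ near $0$. The remainder is integrable because $2s<1$. Away from $\phi=0$ the total cross section is finite. Other speeds follow by scaling. ∎

### A.2. Dependence on the initial state

**Lemma A.2.** *Suppose that $|v|^2/2+|y|^{-p}$ ranges over a compact subset of $(0,\infty)$. Then $v_+$ is $C^1$, and*

$$
|\nabla_yv_+|\le C,\qquad|\nabla_vv_+|\le C|y|,\qquad |v_+-v|\le C|y|^{-p}\ \text{ if }y\cdot v\ge0 .
$$

*For $b\perp v$, we have $v_+(b-\xi\hat v,v)\to v'(v,b)$ locally uniformly as $\xi\to\infty$. The map $v'$ is locally Lipschitz on $\{v\ne0,\ b\perp v\}$.*

*Proof.* We have $(|y|^2)''=2|v|^2+2p|y|^{-p}\ge c$. Hence $|y(t)|\ge c(1+|t-t_*|)$, where $t_*$ is the time of closest approach, and $|t_*|\le C|y(0)|$. If $t_*\le0$, then $|y(t)|^2\ge|y(0)|^2+ct^2$. Integrating $|k|$ gives the third estimate.

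For a solution $(\mathsf y,\mathsf v)$ of the linearized equation, put $\mathsf z=\mathsf y-(t-t_*)\mathsf v$. Then

$$
|\dot{\mathsf z}|+|\dot{\mathsf v}|\le C(1+|t-t_*|)^{-p}\,(|\mathsf z|+|\mathsf v|).
$$

The coefficient is integrable. Thus $\mathsf v(t)$ converges as $t\to\infty$, locally uniformly in the initial state, and

$$
|\mathsf v(\infty)|\le C\big(|\mathsf y(0)|+(1+|t_*|)|\mathsf v(0)|\big).
$$

This proves the derivative bounds.

Since $v_+$ is constant along the flow, $v\cdot\nabla_yv_+=-k\cdot\nabla_vv_+=O(|y|^{-p})$. Therefore $v_+(b-\xi\hat v,v)$ converges with error $O(\xi^{1-p})$. The energy, the angular momentum and the incoming direction identify the limit as $v'(v,b)$. It is Lipschitz in $b$ by the first bound. Rotation and scaling give the Lipschitz dependence on $(v,b)$. ∎

## References

[AS] R. Alonso, W. Sun, The radiative transfer equation in the forward-peaked regime, *Comm. Math. Phys.* 338 (2015).

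[Ay] N. Ayi, From Newton's law to the linear Boltzmann equation without cut-off, *Comm. Math. Phys.* 350 (2017).

[BBS] C. Boldrighini, L. Bunimovich, Ya. Sinai, On the Boltzmann equation for the Lorentz gas, *J. Stat. Phys.* 32 (1983).

[BH] W. Braun, K. Hepp, The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles, *Comm. Math. Phys.* 56 (1977).

[DHM] Y. Deng, Z. Hani, X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.

[DJW] Y. Deng, N. Jiang, Y. Wu, Long time derivation of the Boltzmann equation from dynamics of short-range potentials, arXiv:2611.20208.

[DL] R. DiPerna, P.-L. Lions, Global weak solutions of Vlasov–Maxwell systems, *Comm. Pure Appl. Math.* 42 (1989).

[Do] R. Dobrushin, Vlasov equations, *Funct. Anal. Appl.* 13 (1979).

[DP] L. Desvillettes, M. Pulvirenti, The linear Boltzmann equation for long-range forces: a derivation from particle systems, *Math. Models Methods Appl. Sci.* 9 (1999).

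[DR] L. Desvillettes, V. Ricci, The Boltzmann–Grad limit of a stochastic Lorentz gas in a force field, *Bull. Inst. Math. Acad. Sin. (N.S.)* 2 (2007), 637–648.

[EK] S. Ethier, T. Kurtz, *Markov Processes: Characterization and Convergence*, Wiley, 1986.

[ET] M. Egginton, F. Theil, Long range particle dynamics and the linear Boltzmann equation, arXiv:1712.04557.

[Ga] G. Gallavotti, Divergences and the approach to equilibrium in the Lorentz and the wind-tree models, *Phys. Rev.* 185 (1969).

[GPV] M. Z. Guo, G. Papanicolaou, S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, *Comm. Math. Phys.* 118 (1988).

[GR] L. Greengard, V. Rokhlin, A fast algorithm for particle simulations, *J. Comput. Phys.* 73 (1987).

[KP] H. Kesten, G. Papanicolaou, A limit theorem for stochastic acceleration, *Comm. Math. Phys.* 78 (1980).

[KT] A. Kolmogorov, V. Tikhomirov, $\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces, *Uspekhi Mat. Nauk* 14 (1959).

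[LP] D. Lazarovici, P. Pickl, A mean field limit for the Vlasov–Poisson system, *Arch. Ration. Mech. Anal.* 225 (2017).

[MRS] P. Markowich, C. Ringhofer, C. Schmeiser, *Semiconductor Equations*, Springer, 1990.

[NSV] A. Nota, S. Simonella, J. Velázquez, On the theory of Lorentz gases with long range interactions, arXiv:1707.04193.

[Sp] H. Spohn, The Lorentz process converges to a random flight process, *Comm. Math. Phys.* 60 (1978).

[Ta] H. Tanaka, Probabilistic treatment of the Boltzmann equation of Maxwellian molecules, *Z. Wahrsch. Verw. Gebiete* 46 (1978).
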